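\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\V}{\mathbb V}
\newcommand{\db}{\overline{\partial}}

\begin{document}

\title[Opers with conjugate monodromy]{Opers with conjugate monodromy,
Hermitian forms and the reality conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A flat bundle on a compact Riemann surface may be an oper both for the given complex
structure and for the conjugate one. The analytic Langlands program predicts that such a
bundle is real, its two oper structures being complex conjugates of each other. We prove
this in every genus for all groups of types $A$, $B$, $C$ and $G_2$. It follows that an
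$\mathrm{SL}_n$--oper whose monodromy preserves a nondegenerate Hermitian form is
self-dual. It also follows that all global complex solutions of the Toda equations, in
genus at least two, satisfy a reality condition. The main theorem is then extended to
differential operators with regular and irregular singular points.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper concerns the intersection of two Lagrangian submanifolds in the space of flat
bundles on a compact connected Riemann surface $X$. Complex conjugation exchanges the two
submanifolds, so it permutes their intersection points. One would normally expect some of
these points to be fixed and the others to come in pairs. We will show that all of them
are fixed.

Let $G$ be a complex semisimple group of adjoint type. The first submanifold
${\mathcal L}_X$ consists of the monodromy representations of the $G$--opers on $X$
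\cite{BD}. For $G=\mathrm{PGL}_2$ the opers are the projective structures on $X$, and for
$G=\mathrm{PGL}_n$ they are linear differential equations of order $n$ without singular
points. The second submanifold ${\mathcal L}_{\overline X}$ is defined in the same way
using the conjugate Riemann surface $\overline X$. A point of
${\mathcal L}_X\cap{\mathcal L}_{\overline X}$ thus amounts to a pair $(\chi,\chi')$ of
opers on $X$ whose monodromy representations are complex conjugate. The pairs with
$\chi=\chi'$ are the \emph{real opers}.

These pairs appear in the analytic form of the Langlands correspondence proposed by
Teschner \cite{Te} and by Etingof, Frenkel and Kazhdan \cite{EFK1}, \cite{EFK2}. There the
two opers record the eigenvalues of the holomorphic and the antiholomorphic quantum Hitchin
Hamiltonians. The relation between their monodromies expresses that an eigenfunction is
single-valued, while the equality $\chi=\chi'$ expresses that the two sets of Hamiltonians
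are adjoint to each other. One is led to the statement that
$$
\text{\it every point of ${\mathcal L}_X\cap{\mathcal L}_{\overline X}$ is a real oper},
$$
which we call the reality conjecture. In the gauge theoretic account of Gaiotto and Witten
\cite{GW}, the intersection points form a basis of a space of states, and the conjecture is
what the positivity of the Hermitian form on that space requires.

Earlier work addresses the local structure of the intersection. For $\mathrm{PGL}_2$,
Faltings proved that the real opers are isolated \cite{Fa}, and Goldman classified those
with Fuchsian monodromy \cite{Go}. Baba proved, again for $\mathrm{PGL}_2$, that the
holonomy varieties of any two distinct marked Riemann surfaces meet in a discrete set
\cite{Ba}. In higher rank, Wakabayashi treated the real opers that come from the principal
$\mathrm{SL}_2$ \cite{Wa}. Recently Dimakis and Wentworth showed that the
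$\mathrm{SL}_n$--opers meet the real locus transversally \cite{DW}; they report that
Etingof has announced the resulting discreteness as well. These results do not exclude
intersection points with $\chi\neq\chi'$, and we know of no earlier proof of the
conjecture for any $\mathrm{PGL}_n$ with $n\geq 3$.

Our main theorem is that two differential operators on $X$ with complex conjugate monodromy
are equal (Theorem \ref{thm1}). This proves the reality conjecture for every $G$ whose
simple factors are of type $A$, $B$, $C$ or $G_2$ (Theorem \ref{thm2}). The proof uses the
description of an oper by a single scalar equation. It does not cover the types $D_m$ with
$m\geq 4$, $E$ and $F$, and we make no claim about them.

The isomorphism between the monodromies is encoded in a smooth section of a line bundle on
$X$. The difference of the two operators is applied to this section, and the square of the
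absolute value of the result turns out to be an exact two-form. The infinitesimal
counterpart of this square is due to Dimakis and Wentworth. They observed that a natural
Hermitian form on the tangent space at a real oper is, up to sign, the integral of a square
\cite[Proposition 3.3]{DW}. Proposition \ref{prop1} below is a finite version of their
observation, in which neither operator is assumed to be real.

The main theorem has a consequence that a count of parameters does not suggest. The opers,
and the representations into $\mathrm{SU}(p,q)$, both have half the dimension of the
character variety. Yet they meet only inside the character variety of the orthogonal or the
symplectic group (Theorem \ref{thm3}). Another consequence is a reality theorem for the
complex solutions of the Toda and Liouville equations (Theorem \ref{thm4},
Corollary \ref{cor2}).

Finally we allow singular points, regular or irregular. The two operators should then have
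the same singular parts, and the isomorphism should respect the growth of solutions
(Theorem \ref{thm5}). The growth condition is automatic for the opers with unipotent local
monodromy that occur in the ramified correspondence (Corollaries \ref{cor3}
and \ref{cor4}).

\section{Differential operators on a Riemann surface}

\subsection{Operators and their transposes}

Let $Y$ be a connected Riemann surface, not necessarily compact, with holomorphic cotangent
bundle $K$. Fix a square root $K^{1/2}$ and an integer $n\geq 2$, and put
$$
L\,:=\,K^{(1-n)/2}\, ,\qquad\text{so that}\qquad L\otimes K^n\,=\,L^*\otimes K\, .
$$
Let ${\mathcal D}_n(Y)$ denote the space of holomorphic differential operators
$D: L\longrightarrow L^*\otimes K$ of order $n$ with principal symbol $1$. A local
coordinate $z$ trivializes these line bundles. Writing $\partial=\partial/\partial z$, we
have
\begin{equation}\label{e1}
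D\,=\,\sum_{j=0}^n a_j\,\partial^{\,n-j}\, ,\qquad a_0\,=\,1\, ,
\end{equation}
with holomorphic coefficients $a_j$. The holomorphic solutions of $Dy=0$ form a local
system $\V_D$ of rank $n$.

The transpose of $D$ is again an operator from $L$ to $L^*\otimes K$. It is given locally by
$$
D^t\eta\,=\,\sum_{j=0}^n(-\partial)^{n-j}(a_j\eta)\, .
$$
The \emph{dual} of $D$ is $D^\vee:=(-1)^nD^t\in{\mathcal D}_n(Y)$. We have
$(D^\vee)^\vee=D$, and $D$ is called \emph{self-dual} if $D^\vee=D$.

The condition $a_1=0$ says that $D-D^\vee$ has order at most $n-2$, so it does not depend
on the coordinate. The operators satisfying it form a subspace
$$
{\rm Op}_n(Y)\,\subset\,{\mathcal D}_n(Y)\, ,
$$
whose elements are called $\mathrm{SL}_n$--opers. For such an operator, the Wronskian of a
basis of solutions is a constant section of
$L^n\otimes K^{n(n-1)/2}={\mathcal O}_Y$. Hence the monodromy of $\V_D$ has determinant one.

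\subsection{The Lagrange identity}

For $D$ as in \eqref{e1}, and local sections $s,\,t$ of $L$, define
\begin{equation}\label{e2}
[s,t]_D\,:=\,\sum_{j=0}^{n-1}\ \sum_{l=0}^{n-j-1}(-1)^l\,
\partial^{\,n-j-1-l}s\cdot\partial^{\,l}(a_jt)\, .
\end{equation}
The derivative of the inner sum telescopes, and this gives the Lagrange identity
\begin{equation}\label{e3}
\partial\,[s,t]_D\,=\,t\cdot Ds-s\cdot D^tt\, .
\end{equation}
It is valid for smooth $s$ and $t$ as well as for holomorphic ones.

A holomorphic bidifferential operator all of whose values are locally constant is zero.
Therefore \eqref{e3} characterizes $[\ ,\ ]_D$, and the local expressions \eqref{e2} patch
together to a bidifferential operator $L\times L\longrightarrow{\mathcal O}_Y$.

Expanding \eqref{e2}, we get
\begin{equation}\label{e4}
[s,t]_D\,=\,\sum_{a+b\leq n-1}c_{ab}\,\partial^as\cdot\partial^bt\, .
\end{equation}
Here $c_{ab}=(-1)^b$ if $a+b=n-1$. In general $c_{ab}$ is a linear combination, with
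constant coefficients, of the derivatives $\partial^{\,l}a_j$ with $j+l=n-1-a-b$. In
particular the matrix $(c_{ab})$ is invertible. By \eqref{e3}, the bracket restricts to a
perfect pairing of local systems
\begin{equation}\label{e5}
\V_D\otimes\V_{D^\vee}\,\longrightarrow\,{\mathbb C}\, .
\end{equation}

\subsection{Action on smooth sections}

Let $N$ be a unitary local system of rank one on $Y$. The associated flat line bundle is
also denoted by $N$, and it will always be trivialized by flat sections of length one.

For any holomorphic line bundle $F$, the transition functions of $\overline F\otimes N$ are
antiholomorphic, so they commute with $\partial$. Hence each $D\in{\mathcal D}_n(Y)$ defines
an operator on smooth sections
$$
D\,:\,C^\infty(L\otimes\overline F\otimes N)\,\longrightarrow\,
C^\infty(L^*\otimes K\otimes\overline F\otimes N)\, .
$$
In the same way, for $E=\sum_j b_j\partial^{\,n-j}\in{\mathcal D}_n(Y)$, the conjugate
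operator $\overline E=\sum_j\overline{b_j}\,\db^{\,n-j}$ acts on smooth sections of
$F\otimes\overline L\otimes N$. On sections of $L\otimes\overline L\otimes N$ we have
\begin{equation}\label{e6}
D\,\overline E\,=\,\overline E\,D\, ,
\end{equation}
because the coefficients of $D$ are holomorphic and those of $\overline E$ are
antiholomorphic.

For a smooth section $u$ of $L\otimes\overline L\otimes N$, consider the locally defined
matrix
\begin{equation}\label{e7}
M(u)\,:=\,\big(\partial^a\db^{\,b}u\big)_{0\leq a,b\leq n-1}\, .
\end{equation}

\begin{lemma}\label{lem1}
Let $D,\,E\in{\mathcal D}_n(Y)$. Multiplication of sections identifies the local system
$\V_D\otimes\overline{\V_E}\otimes N$ with the sheaf of smooth sections $u$ of
$L\otimes\overline L\otimes N$ such that
$$
Du\,=\,0\,=\,\overline Eu\, .
$$
The tensor corresponding to $u$ is nondegenerate if and only if $M(u)$ is invertible. In
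that case $D$ is the only element of ${\mathcal D}_n(Y)$ that annihilates $u$.
\end{lemma}

\begin{proof}
Work on a coordinate disc. Take bases $(y_i)$ of $\V_D$ and $(\eta_j)$ of $\V_E$, with
Wronskian matrices $W_y=(\partial^ay_i)$ and $W_\eta=(\partial^b\eta_j)$. For a constant
matrix $c$, the section $u=\sum c_{ij}y_i\overline{\eta_j}$ satisfies both equations, and
$$
M(u)\,=\,W_y\,c\,\overline{W_\eta}^{\,T}\, .
$$
Since Wronskian matrices are invertible, $M(u)$ takes any prescribed value at a given point
for exactly one $c$.

On the other hand, for any smooth solution $u$ we have $\partial M(u)=AM(u)$ and
$\db M(u)=M(u)B$. Here $A$ is the companion matrix of $D$, and $B$ is the transposed
companion matrix of $\overline E$. So $u$ is determined by the value of $M(u)$ at one point.
This proves the first two statements.

If $D'\in{\mathcal D}_n(Y)$ also annihilates $u$, then $D-D'$ is a holomorphic operator of
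order less than $n$ that annihilates every $\db^{\,b}u$. Its coefficients give a linear
relation among the rows of $M(u)$. Hence $D=D'$ when $M(u)$ is invertible.
\end{proof}

\section{Operators with conjugate monodromy}

Let $w$ be a smooth section of $L^*\otimes K\otimes\overline L\otimes N$. The transition
functions of $L^*\otimes\overline L\otimes N$ have absolute value one. Therefore
$|w|^2\,dz\wedge d\overline z$ is a globally defined two-form on $Y$. No metric is involved
in its definition.

\begin{proposition}\label{prop1}
Let $D'\in{\mathcal D}_n(Y)$, and let $u$ be a smooth section of
$L\otimes\overline L\otimes N$ such that $\overline{(D')^\vee}\,u=0$. Put $w:=D'u$. Then
$$
\theta\,:=\,[u,\overline w]_{D'}\,d\overline z
$$
is a globally defined $(0,1)$--form on $Y$, and
\begin{equation}\label{e8}
d\theta\,=\,|w|^2\,dz\wedge d\overline z\, .
\end{equation}
If $Y$ is compact, then $D'u=0$.
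\end{proposition}

\begin{proof}
The sections $u$ and $\overline w$ take values in
$$
L\otimes(\overline L\otimes N)\qquad\text{and}\qquad
L\otimes(\overline L^*\otimes\overline K\otimes\overline N)
$$
respectively. The two line bundles in parentheses have antiholomorphic transition functions,
and their tensor product is $\overline K$. The bracket is globally defined on $L\times L$
and involves only $\partial$. Hence $[u,\overline w]_{D'}$ is a global section of
$\overline K$.

From \eqref{e6} we have
$$
\overline{(D')^\vee}\,w\,=\,\overline{(D')^\vee}\,D'u\,=\,D'\,\overline{(D')^\vee}\,u\,=\,0\, .
$$
Taking the complex conjugate gives $(D')^t\,\overline w=0$. Now apply \eqref{e3} with $s=u$
and $t=\overline w$:
$$
\partial\,[u,\overline w]_{D'}\,=\,\overline w\cdot D'u-u\cdot(D')^t\,\overline w\,=\,|w|^2\, .
$$
This is \eqref{e8}. If $Y$ is compact, Stokes' theorem shows that the nonnegative form
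$\sqrt{-1}\,|w|^2\,dz\wedge d\overline z$ has integral zero. So $w=0$.
\end{proof}

Let $D,\,D'\in{\mathcal D}_n(Y)$. By a \emph{conjugation} from $D'$ to $D$ we mean a
conjugate-linear isomorphism of local systems
$$
\sigma\,:\,\V_{D'}\,\longrightarrow\,\V_D\otimes N\, ,
$$
where $N$ is some unitary local system of rank one. A conjugation exists exactly when the
complex conjugate of the monodromy of $D'$ is isomorphic to the monodromy of $D$ twisted by
a unitary character.

Given $\sigma$, take a local basis $y_1,\dots,y_n$ of $\V_{D'}$. Let $\eta_1,\dots,\eta_n$
be the dual basis of $\V_{(D')^\vee}$ for the pairing \eqref{e5}, and define
\begin{equation}\label{e9}
u_\sigma\,:=\,\sum_{i=1}^n\sigma(y_i)\,\overline{\eta_i}\, .
\end{equation}
As $\sigma$ is conjugate-linear, this sum does not depend on the basis. Thus $u_\sigma$ is
a global section of $L\otimes\overline L\otimes N$. It corresponds to a nondegenerate
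tensor in Lemma \ref{lem1}, and it satisfies
\begin{equation}\label{e10}
Du_\sigma\,=\,0\, ,\qquad\overline{(D')^\vee}\,u_\sigma\,=\,0\, .
\end{equation}

From now on $X$ is a compact connected Riemann surface.

\begin{theorem}\label{thm1}
Let $D,\,D'\in{\mathcal D}_n(X)$. If there is a conjugation from $D'$ to $D$, then $D=D'$.
\end{theorem}

\begin{proof}
The second equation in \eqref{e10} and Proposition \ref{prop1} give $D'u_\sigma=0$. By
Lemma \ref{lem1}, the only element of ${\mathcal D}_n(X)$ that annihilates $u_\sigma$
is $D$.
\end{proof}

\section{Holomorphic and antiholomorphic opers}

\subsection{Opers for a semisimple group}

Let $G$ be a complex semisimple group of adjoint type with Lie algebra $\mathfrak g$. Let
$\{e,h,f\}$ be a principal $\mathfrak{sl}_2$--triple, and let ${\mathfrak g}^e$ be the
centralizer of $e$. We shall use the following standard facts; see \cite{BD} for the first
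two and \cite{We} for the third.
\begin{enumerate}
\item The isomorphism classes of $\mathrm{PGL}_n$--opers on $Y$ correspond bijectively to
the elements $D\in{\rm Op}_n(Y)$. The monodromy of the oper is the projectivization of the
monodromy of $\V_D$.

\item Fix a $\mathrm{PGL}_2$--oper on $Y$. Up to isomorphism, every $G$--oper is obtained
from the induced $G$--oper by adding a unique holomorphic one-form with values in the
associated bundle with fiber ${\mathfrak g}^e$. Locally, this is the normal form
$\partial+f+v(z)$ with $v(z)\in{\mathfrak g}^e$.

\item If $X$ has genus at least two and $D\in{\rm Op}_n(X)$, then $\V_D$ is irreducible.
\end{enumerate}

Let $x\longmapsto\overline x$ denote the conjugation of $G$ with respect to its split real
form. Conjugating the transition functions and the connection matrices turns a $G$--oper
$\chi$ on $X$ with monodromy $\rho$ into a $G$--oper $\overline\chi$ on $\overline X$ with
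monodromy $\overline\rho$. Every $G$--oper on $\overline X$ arises in this way.

Suppose that $G$ is simple of type $A_m$, $B_m$, $C_m$ or $G_2$. Then $\mathfrak g$ has a
standard representation, of dimension
$$
n\,=\,m+1\, ,\quad 2m+1\, ,\quad 2m\, ,\quad 7
$$
respectively, on which $e$ acts with a single Jordan block. This representation is defined
over $\mathbb R$ for the split form. So it gives an embedding
$\iota: G\longrightarrow\mathrm{PGL}_n$ that commutes with conjugation and takes the
principal triple to a principal triple. Extension of the structure group by $\iota$ takes a
$G$--oper $\chi$ on $Y$ to a $\mathrm{PGL}_n$--oper, and hence to an operator
$D_\chi\in{\rm Op}_n(Y)$.

\begin{lemma}\label{lem2}
For $G$ as above, the map $\chi\longmapsto D_\chi$ is injective on isomorphism classes. If
the monodromy representations of $\chi$ and $\chi'$ are complex conjugate, up to an inner
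automorphism of $G$, then there is a conjugation from $D_{\chi'}$ to $D_\chi$.
\end{lemma}

\begin{proof}
The first statement follows from the uniqueness in (2), because ${\mathfrak g}^e$ injects
into $\mathfrak{sl}_n^{\,e}$.

For the second, let $r$ and $r'$ be the monodromy representations of $\V_{D_\chi}$ and
$\V_{D_{\chi'}}$. For suitable bases, $r$ and $\overline{r'}$ have the same image in
$\mathrm{PGL}_n$ at every element of $\pi_1(Y)$. Hence $\overline{r'}=\nu\cdot r$ for a
character $\nu$. Both representations have determinant one, so $\nu^n=1$. In particular
$\nu$ is unitary.
\end{proof}

\subsection{The reality conjecture}

\begin{theorem}\label{thm2}
Let $G$ be a complex semisimple group of adjoint type whose simple factors are of type $A$,
$B$, $C$ or $G_2$. Suppose that $\rho:\pi_1(X)\longrightarrow G$ is the monodromy of a
$G$--oper $\chi$ on $X$, and also of a $G$--oper $\psi$ on $\overline X$. Then
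\begin{enumerate}
\item $\psi$ is isomorphic to $\overline\chi$, and

\item $\overline\rho$ is conjugate to $\rho$ by an element of $G$.
\end{enumerate}
If $X$ has genus at least two, then $\rho$ takes values in a real form of $G$ that is inner
to the split form.
\end{theorem}

\begin{proof}
An oper for a product of groups is a tuple of opers for the factors, so we may assume that
$G$ is simple. Write $\psi=\overline{\chi'}$, where $\chi'$ is a $G$--oper on $X$ with
monodromy $\overline\rho$. By Lemma \ref{lem2} and Theorem \ref{thm1} we have
$D_\chi=D_{\chi'}$, and therefore $\chi\cong\chi'$. This proves the two numbered statements.

Write $\overline\rho=\gamma\rho\gamma^{-1}$ with $\gamma\in G$. The antiholomorphic
automorphism $x\longmapsto\gamma^{-1}\overline x\gamma$ fixes the image of $\rho$ pointwise.
Its square is the inner automorphism given by $(\overline\gamma\gamma)^{-1}$, so
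$\overline\gamma\gamma$ centralizes that image. A lift of $\iota(\overline\gamma\gamma)$ to
$\mathrm{GL}_n$ commutes with the monodromy of $D_\chi$ up to $n$--th roots of unity. Hence
it commutes with the monodromy of the pullback of $D_\chi$ to some finite connected
unramified cover of $X$. In genus at least two this pullback is an irreducible oper, so the
lift is a scalar. Thus $\overline\gamma\gamma=1$, and the above automorphism is an involution
defining the required real form.
\end{proof}

\begin{remark}
For $G=\mathrm{PGL}_2$, Theorem \ref{thm2} says that a projective structure on $X$ and a
projective structure on $\overline X$ with the same holonomy are mirror images. When they
are the two conformal boundaries of a quasi-Fuchsian manifold, this is the uniqueness in
Bers' simultaneous uniformization \cite{Be}. Theorem \ref{thm2} does not require the
holonomy to be discrete or the developing maps to be injective.
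\end{remark}

\section{Hermitian forms and the Toda equations}

\subsection{Invariant Hermitian forms}

\begin{theorem}\label{thm3}
Let $D\in{\rm Op}_n(X)$, and suppose that its projective monodromy is contained in a
conjugate of $\mathrm{PU}(p,q)$, where $p+q=n$. Then $D$ is self-dual. Consequently, its
monodromy preserves a nondegenerate bilinear form, which is symmetric for odd $n$ and
alternating for even $n$.
\end{theorem}

\begin{proof}
Each monodromy matrix has determinant one and is a scalar multiple of an element of
$\mathrm{U}(p,q)$. So it lies in $\mathrm{U}(p,q)$. The invariant Hermitian form gives a
conjugate-linear isomorphism $\V_D\longrightarrow\V_D^*$, and $\V_D^*=\V_{D^\vee}$ by
\eqref{e5}. This is a conjugation from $D$ to $D^\vee$. Hence $D=D^\vee$ by
Theorem \ref{thm1}.

Now \eqref{e5} is an invariant bilinear form on $\V_D$. Since $D^t=(-1)^nD$, the
characterization of the bracket by \eqref{e3} shows that $[t,s]_D=(-1)^{n-1}[s,t]_D$.
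\end{proof}

\begin{corollary}\label{cor1}
Let $n=p+q\geq3$.
\begin{enumerate}
\item No Zariski dense subgroup of $\mathrm{PU}(p,q)$ is the monodromy group of a
$\mathrm{PGL}_n$--oper on a compact Riemann surface.

\item Let $\varphi:\widetilde X\longrightarrow{\mathbb C}{\mathbb P}^2$ be a holomorphic
immersion, without inflection points, of the universal cover of $X$. If $\varphi$ is
equivariant for a homomorphism $\pi_1(X)\longrightarrow\mathrm{PU}(2,1)$, then its image is
contained in a conic.
\end{enumerate}
\end{corollary}

\begin{proof}
For $n\geq3$, the stabilizer in $\mathrm{SL}_n$ of a nondegenerate symmetric or alternating
form has positive codimension. This gives the first statement.

In the second, the Wronskian of a local lift of $\varphi$ to ${\mathbb C}^3$ does not
vanish. Normalize the lift so that its Wronskian is $1$. Its components are then a basis of
solutions of an operator $D\in{\rm Op}_3(X)$. By Theorem \ref{thm3} this operator is
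self-dual, so locally $D=\partial^3+4Q\partial+2Q'$ for a holomorphic function $Q$. Its
solutions are spanned by $y_1^2,\,y_1y_2,\,y_2^2$, where $y_1,\,y_2$ is a basis of solutions
of $y''+Qy=0$. These three functions satisfy the equation of a conic.
\end{proof}

\subsection{Complex solutions of the Toda equations}

Let $u$ be a smooth complex valued section of $L\otimes\overline L$ on $X$. Put $\tau_0=1$,
and let $\tau_j$ be the leading principal minor of size $j$ of the matrix \eqref{e7}. A
change of coordinate multiplies $M(u)$ on the two sides by triangular matrices. It follows
that $\tau_j$ is a global section of $(K^{1/2}\otimes\overline K^{1/2})^{-j(n-j)}$; in
particular $\tau_n$ is a function. Sylvester's determinant identity gives
$$
\tau_j\,\partial\db\tau_j-\partial\tau_j\,\db\tau_j\,=\,\tau_{j-1}\,\tau_{j+1}\, ,
\qquad 1\leq j\leq n-1\, .
$$
When $\tau_n$ is a nonzero constant, these are the Toda equations of type $A_{n-1}$ in
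bilinear form. The sections $\tau_1,\dots,\tau_{n-1}$ are allowed to have zeros.

The following lemma is a form of the classical relation between the Toda equations and
linear differential equations. We include a proof because of these zeros.

\begin{lemma}\label{lem3}
If $\tau_n$ is a nonzero constant, then there are $D,\,E\in{\rm Op}_n(X)$ such that
$$
Du\,=\,0\,=\,\overline Eu\qquad\text{and}\qquad
D^\vee\tau_{n-1}\,=\,0\,=\,\overline{E^\vee}\,\tau_{n-1}\, .
$$
\end{lemma}

\begin{proof}
In a coordinate chart, write $M=M(u)$, and define smooth matrices $A$ and $B$ by
$\partial M=AM$ and $\db M=MB$. Then $A$ is a companion matrix: its only possibly
nonconstant row is the last one, which we write as $(-a_n,\dots,-a_1)$. Likewise $B$ is the
transpose of a companion matrix. Both have trace zero, because $\det M$ is constant.

Let $(r_0,\dots,r_{n-1})$ be the last row of $M^{-1}$, and put
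$r:=r_{n-1}=\tau_{n-1}/\tau_n$ and $r_{-1}:=0$. The equation $\partial(M^{-1})=-M^{-1}A$
gives
\begin{equation}\label{e11}
r_{b-1}\,=\,-\partial r_b+a_{n-b}\,r\, ,\qquad 0\leq b\leq n-1\, .
\end{equation}
If $r$ vanished on a nonempty open set, then by \eqref{e11} a whole row of $M^{-1}$ would
vanish there. So $r$ is nonzero on a dense set.

Equating the mixed derivatives of $M$ gives $(\db A)M=M(\partial B)$. The left side is zero
outside the last row, and the right side is zero outside the last column. So both are zero
except for the corner entry, say $\phi$. Multiplying by $M^{-1}$ and taking the trace, we get
$\phi\,r=\db({\rm trace}\,A)=0$. Hence $\phi=0$. Thus $A$ is holomorphic and $B$ is
antiholomorphic.

These matrices define local operators $D$ and $E$ with $Du=0=\overline Eu$. By the
uniqueness in Lemma \ref{lem1}, applied to $u$ and to $\overline u$, they patch together to
elements of ${\rm Op}_n(X)$. Eliminating $r_0,\dots,r_{n-2}$ from \eqref{e11} gives
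$D^tr=0$. The same computation with the last column of $M^{-1}$ gives
$\overline{E^t}\,r=0$.
\end{proof}

\begin{theorem}\label{thm4}
Let $X$ have genus at least two, and let $u$ be a smooth complex valued section of
$L\otimes\overline L$ for which $\tau_n$ is a nonzero constant. Then
$\tau_{n-1}=c\,\overline{\tau_1}$ for some constant $c\neq0$.
\end{theorem}

\begin{proof}
Take $D$ and $E$ as in Lemma \ref{lem3}. Proposition \ref{prop1}, with $D'=E^\vee$, gives
$E^\vee u=0$. Hence $E^\vee=D$ by Lemma \ref{lem1}. It follows that $\tau_{n-1}$ and
$\overline{\tau_1}=\overline u$ are both annihilated by $E$ and by $\overline D$. By
Lemma \ref{lem1}, they are nonzero global sections of $\V_E\otimes\overline{\V_D}$. The two
local systems are irreducible, so the space of such sections has dimension at most one.
\end{proof}

For $n=2$ we get a statement on the Liouville equation.

\begin{corollary}\label{cor2}
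Let $X$ have genus at least two. Every smooth complex valued section $u$ of
$K^{-1/2}\otimes\overline K^{-1/2}$ satisfying
$$
u\,\partial\db u-\partial u\,\db u\,=\,-1
$$
is real valued.
\end{corollary}

\begin{proof}
By Theorem \ref{thm4} we have $u=c\,\overline u$. Since $\overline u$ satisfies the same
equation, $c^2=1$. Suppose that $c=-1$. Then $v=\sqrt{-1}\,u$ is real, and
$v\,\partial\db v=1+|\partial v|^2$. So $v$ has no zeros, and $v^{-2}|dz|^2$ is a metric of
curvature $4$ on $X$. This contradicts the Gauss--Bonnet theorem.
\end{proof}

\section{Operators with singular points}

\subsection{Conjugations of moderate growth}

Fix a finite subset $S\subset X$, and put $Y=X\setminus S$. The genus of $X$ is arbitrary.
Let $D,\,D'\in{\mathcal D}_n(Y)$, and let $\sigma$ be a conjugation from $D'$ to $D$ over $Y$.

Take a point $x\in S$ and a coordinate $z$ centered at it. Let $a_j$ and $a'_j$ be the
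coefficients of $D$ and $D'$ in this coordinate. For a real number $k\geq1$, put
$$
\lambda\,:=\,|z|^{-k}\, ,\qquad
\|y\|\,:=\,\sum_{a=0}^{n-1}\lambda^{\frac{n-1}{2}-a}\,|\partial^ay|\, ,
$$
where $y$ is a local holomorphic section of $L$ or of $L\otimes N$. So $\|y\|$ is a
pointwise norm of the $(n-1)$--jet of $y$.

We say that $(D,D',\sigma)$ is \emph{moderate at} $x$ if there are constants $k\geq1$, $C>0$
and $\delta,\,\epsilon\geq0$, with $\delta+2\epsilon<1$, such that the following hold in a
punctured neighborhood of $x$:
\begin{enumerate}
\item[(M1)] $|a_j|,\ |a'_j|\,\leq\,C\lambda^j$ for $1\leq j\leq n$;

\item[(M2)] $|a_j-a'_j|\,\leq\,C|z|^{-\delta}\lambda^{j-1}$ for $1\leq j\leq n$;

\item[(M3)] $\|\sigma(y)\|\,\leq\,C|z|^{-\epsilon}\|y\|$ for every local section $y$ of
$\V_{D'}$.
\end{enumerate}
The value $k=1$ corresponds to regular singular points, and larger values allow irregular
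ones. Condition (M2) asks that the most singular terms of the two operators agree.
Condition (M3) asks that $\sigma$ respect the growth of solutions.

\begin{theorem}\label{thm5}
If $(D,D',\sigma)$ is moderate at every point of $S$, then $D=D'$.
\end{theorem}

\begin{proof}
Let $u=u_\sigma$ be the section in \eqref{e9}, and let $w=D'u$ and $\theta$ be as in
Proposition \ref{prop1}. We shall estimate $\theta$ near a point of $S$. The letter $C$ will
denote various constants independent of $z$.

By (M1) and Cauchy's estimates, $|\partial^{\,l}a'_j|\leq C\lambda^j|z|^{-l}\leq
C\lambda^{j+l}$. So the coefficients in \eqref{e4} for $D'$ satisfy
\begin{equation}\label{e12}
|c_{ab}|\,\leq\,C\lambda^{n-1-a-b}\, .
\end{equation}
In terms of the scaled derivatives $\lambda^{\frac{n-1}{2}-a}\partial^ay$, the pairing
\eqref{e5} has the matrix $(\lambda^{a+b-(n-1)}c_{ab})$. This matrix is bounded, has entries
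$\pm1$ on the antidiagonal, and is zero below the antidiagonal. Hence its inverse is bounded
too.

At a given point $z$, choose the basis $(y_i)$ in \eqref{e9} whose scaled derivatives at $z$
form the identity matrix. The dual basis then satisfies $\|\eta_i\|\leq C$ at $z$, while (M3)
gives $\|\sigma(y_i)\|\leq C|z|^{-\epsilon}$. Since $u$ does not depend on the basis, we
obtain
\begin{equation}\label{e13}
|\partial^a\db^{\,b}u|\,\leq\,C|z|^{-\epsilon}\lambda^{a+b-(n-1)}\, ,
\qquad 0\leq a,\,b\leq n-1\, .
\end{equation}

As $Du=0$, we have $w=\sum_{j=1}^n(a'_j-a_j)\,\partial^{\,n-j}u$. The coefficients in this
sum are holomorphic. So (M2) and \eqref{e13} give
\begin{equation}\label{e14}
|\partial^b\overline w|\,=\,|\db^{\,b}w|\,\leq\,C|z|^{-\delta-\epsilon}\lambda^b\, ,
\qquad 0\leq b\leq n-1\, .
\end{equation}
Substitute \eqref{e12}, \eqref{e13} and \eqref{e14} into \eqref{e4}. The powers of $\lambda$
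cancel, and we are left with
$$
\big|[u,\overline w]_{D'}\big|\,\leq\,C|z|^{-\delta-2\epsilon}\, .
$$
Thus the integral of $\theta$ over the circle $|z|=t$ is $O(t^{1-\delta-2\epsilon})$, which
tends to zero with $t$.

Now integrate \eqref{e8} over the complement of the discs of radius $t$ around the points of
$S$, and let $t\to0$. It follows that $w=0$. Hence $D=D'$ by Lemma \ref{lem1}.
\end{proof}

\subsection{Regular singular points}

\begin{corollary}\label{cor3}
Let $D,\,D'\in{\mathcal D}_n(X\setminus S)$ have regular singularities, with the same indicial
polynomial at each point of $S$. Assume that at each point the real parts of any two exponents
differ by less than $1/2$. If there is a conjugation from $D'$ to $D$, then $D=D'$.
\end{corollary}

\begin{proof}
Take $k=1$ and $\delta=0$. Condition (M1) is Fuchs' criterion for regularity, and (M2) is the
equality of the indicial polynomials. It remains to check (M3).

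The vector $J(y)=(y,\,z\partial y,\,\dots,\,z^{n-1}\partial^{n-1}y)$ has norm comparable to
$|z|^{(n-1)/2}\|y\|$. For a solution $y$ of $D$, it satisfies a system $z\,\partial J=A(z)J$,
where $A$ is holomorphic at $0$ and the eigenvalues of $A(0)$ are the exponents. No two
exponents differ by a nonzero integer. Hence the system has a fundamental matrix
$\Phi=P(z)z^{A(0)}$, with $P$ holomorphic and invertible at $0$ \cite[Chapter 4]{CL}. Let
$\Phi'$ be the corresponding fundamental matrix for $D'$.

Let $\mu_-$ and $\mu_+$ be the smallest and the largest real part of an exponent. On a slit
disc, for every $\kappa>0$,
$$
|\Phi|\,\leq\,C|z|^{\mu_--\kappa}\qquad\text{and}\qquad
|(\Phi')^{-1}|\,\leq\,C|z|^{-\mu_+-\kappa}\, .
$$
On the same domain, $J(\sigma(y))=\Phi\,c\,\overline{(\Phi')^{-1}J(y)}$ for a constant matrix
$c$. Two slit discs cover the punctured disc, so (M3) holds with
$\epsilon=\mu_+-\mu_-+2\kappa$. This number is less than $1/2$ for small $\kappa$, and
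Theorem \ref{thm5} applies.
\end{proof}

The opers in the ramified correspondence of \cite{EFK1} have regular singularities with
nilpotent residues. For such an oper $\chi$, all the exponents of $D_\chi$ at the points of
$S$ are equal to $(n-1)/2$.

\begin{corollary}\label{cor4}
\mbox{}
\begin{enumerate}
\item Let $G$ be as in Theorem \ref{thm2}. Let $\chi$ and $\chi'$ be $G$--opers on
$X\setminus S$ having regular singularities with nilpotent residues at the points of $S$. If
their monodromy representations are complex conjugate, then $\chi\cong\chi'$.

\item Let $D\in{\rm Op}_n(X\setminus S)$ have regular singularities with all exponents equal
to $(n-1)/2$. If its monodromy preserves a nondegenerate Hermitian form, then $D$ is self-dual.
\end{enumerate}
\end{corollary}

\begin{proof}
For the first statement, apply Lemma \ref{lem2} and Corollary \ref{cor3} to each simple factor
of $G$. For the second, recall that the exponents of $D^\vee$ are the numbers $n-1-\mu$, where
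$\mu$ runs over the exponents of $D$. So Corollary \ref{cor3} applies to the conjugation from
$D$ to $D^\vee$ given by the Hermitian form.
\end{proof}

\begin{remark}
Condition (M3) cannot be omitted from Theorem \ref{thm5}. For four general points of
${\mathbb C}{\mathbb P}^1$, there are two cubic rational functions with these critical points
that do not differ by a M\"obius transformation \cite{Gb}. Their Schwarzian derivatives define
two distinct operators of order two. Both have the exponents $-1/2$ and $3/2$ at each of the
four points, and both have trivial projective monodromy. So (M1) and (M2) hold and a
conjugation exists, although the operators are different.
\end{remark}

\begin{thebibliography}{EFK2}

\bibitem[Ba]{Ba} S. Baba, Bers' simultaneous uniformization and the intersection of Poincar\'e
holonomy varieties, {\it Geom. Funct. Anal.} {\bf 33} (2023), 1379--1453.

\bibitem[BD]{BD} A. Beilinson and V. Drinfeld, Opers, arXiv:math/0501398.

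\bibitem[Be]{Be} L. Bers, Simultaneous uniformization, {\it Bull. Amer. Math. Soc.} {\bf 66}
(1960), 94--97.

\bibitem[CL]{CL} E. A. Coddington and N. Levinson, {\it Theory of ordinary differential
equations}, McGraw-Hill, New York, 1955.

\bibitem[DW]{DW} P. Dimakis and R. A. Wentworth, Discreteness of real $\mathrm{SL}_n$-opers,
arXiv:2610.07453.

\bibitem[EFK1]{EFK1} P. Etingof, E. Frenkel and D. Kazhdan, An analytic version of the
Langlands correspondence for complex curves, arXiv:1908.09677.

\bibitem[EFK2]{EFK2} P. Etingof, E. Frenkel and D. Kazhdan, Hecke operators and analytic
Langlands correspondence for curves over local fields, {\it Duke Math. J.} {\bf 172} (2023),
2015--2071.

\bibitem[Fa]{Fa} G. Faltings, Real projective structures on Riemann surfaces,
{\it Compositio Math.} {\bf 48} (1983), 223--269.

\bibitem[GW]{GW} D. Gaiotto and E. Witten, Gauge theory and the analytic form of the geometric
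Langlands program, arXiv:2107.01732.

\bibitem[Gb]{Gb} L. R. Goldberg, Catalan numbers and branched coverings by the Riemann sphere,
{\it Adv. Math.} {\bf 85} (1991), 129--144.

\bibitem[Go]{Go} W. M. Goldman, Projective structures with Fuchsian holonomy,
{\it J. Differential Geom.} {\bf 25} (1987), 297--326.

\bibitem[Te]{Te} J. Teschner, Quantisation conditions of the quantum Hitchin system and the
real geometric Langlands correspondence, arXiv:1707.07873.

\bibitem[Wa]{Wa} Y. Wakabayashi, Opers with real monodromy and Eichler--Shimura isomorphism,
arXiv:2309.12203.

\bibitem[We]{We} R. A. Wentworth, Higgs bundles and local systems on Riemann surfaces, in
{\it Geometry and quantization of moduli spaces}, Birkh\"auser, 2016, 165--219.

\end{thebibliography}

\end{document}
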